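# Integral Models of Shimura Varieties with Compact Factors as Fibre Products, in Arbitrary Mixed Characteristic

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** We construct Igusa stacks, at every prime $p$, for Shimura varieties whose simple factors have compact factors. All types are allowed, including the exceptional ones. We then show that, for every parahoric group scheme, the fibre product of the Igusa stack with the stack of shtukas is a normal projective scheme. For these varieties this proves, over $\overline{\mathbb F}_p$, Scholze's fibre product conjecture in its integral form. The schemes obtained are the canonical integral models, and they are smooth at hyperspecial level. Thus the projective case of Vasiu's existence theorem is freed from its restrictions on the type and on the prime, extended to parahoric levels, and sharpened to a formula for the model.

**Key words**: Shimura varieties, integral models, Igusa stacks, shtukas, $F$-crystals.

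**MSC 2020**: 11G18, 14F30, 14G35, 14G45.

**Contents.** §1. Introduction. §2. Preliminaries. §3. Proof of 1.4. §4. Proof of 1.5. §5. Crystalline applications. §6. Proof of 1.6 and complements. References.

## §1. Introduction

Fix a prime $p$ and put $k=\overline{\mathbb F}_p$. All v-stacks are over $\operatorname{Spd}k$, and our language is that of [SW] and [FS]. The letter $C$ denotes a complete, algebraically closed, non-archimedean field.

A *product of points* is an affinoid perfectoid space $\operatorname{Spa}(R,R^+)$ with $R^+=\prod C_i^+$. Such spaces form a basis of the v-topology. A function on one of them vanishes if it vanishes at the *principal points* $\operatorname{Spa}C_i$.

Let $F$ be a finite extension of $\breve{\mathbb Q}_p$ and let $S$ be affinoid perfectoid. We write $\mathcal Y_S$ for the adic space over $F$ with $\mathcal Y_S^\diamond=S\times\operatorname{Spd}F$. It is a union of affinoid annuli $\mathcal Y_{S,I}$, with rings $B_I(S)$. An untilt $S^\sharp$ over $F$ is a divisor in $\mathcal Y_S$, called the *leg*.

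**1.1. A review of the problem.** Let $(G,X)$ be a Shimura datum with Hodge cocharacter $\mu$. Let $E$ be the completion of its reflex field at a prime above $p$. We assume throughout:

(∗) *The centre of $G$ has the same split rank over $\mathbb Q$ and over $\mathbb R$. The group $G^{\rm ad}$ is non-trivial, and each of its simple factors has a compact factor over $\mathbb R$.*

The condition on the centre is the standing one of [PR]. The condition on compact factors is the one under which Vasiu's main theorem [Va, 1.6 2)] gives smooth projective models. That theorem also requires preabelian type, hyperspecial level, and further conditions if $p\le3$.

Fix a neat $K^p\subset G(\mathbb A_f^p)$. For $K\subset G(\mathbb Q_p)$ compact open, let $\mathrm{Sh}_K$ be the Shimura variety of level $KK^p$ over $\breve E$. It is projective; let $d$ be its dimension. Put $\mathrm{Sh}_\infty=\varprojlim\mathrm{Sh}_K^\diamond$.

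**1.2. Definitions.** **1)** Let $\mathrm{Fl}\to\operatorname{Spd}\breve E$ be the flag variety of modifications of type $\mu$ of the trivial $G$-bundle on the Fargues–Fontaine curve. It is a v-cover of an open substack $\mathrm{Bun}_{G,\mu}\subset\mathrm{Bun}_G$. Let $\pi:\mathrm{Sh}_\infty\to\mathrm{Fl}$ be the Hodge–Tate map [PR, §4.1].

**2)** For a parahoric model $\mathcal G$ of $G_{\mathbb Q_p}$, let $\mathrm{Sht}_{\mathcal G}\to\operatorname{Spd}O_{\breve E}$ be the stack of $\mathcal G$-shtukas bounded by $\mu$. It maps to $\mathrm{Bun}_{G,\mu}$, and its generic fibre is $[\mathrm{Fl}/\mathcal G(\mathbb Z_p)]$.

**3)** An *Igusa stack* is a v-stack $\mathrm{Igs}$ over $\mathrm{Bun}_{G,\mu}$ together with an isomorphism $\mathrm{Sh}_\infty\simeq\mathrm{Igs}\times_{\mathrm{Bun}_G}\mathrm{Fl}$ over $\mathrm{Fl}$, under which $G(\mathbb Q_p)$ acts through the second factor.

Scholze conjectured that Igusa stacks exist, and that replacing $\mathrm{Fl}$ by $\mathrm{Sht}_{\mathcal G}$ gives the integral model; see [Zh] and [DHKZ3].

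**1.3. Basic notations.** Let $\mathcal E_x$ be the $G$-bundle of a point $x$ of $\mathrm{Sh}_\infty$. For $\mathcal E\in\mathrm{Bun}_{G,\mu}(S)$ put
$$M_{\mathcal E}=S\times_{\mathrm{Bun}_G}\mathrm{Fl},\qquad M_{\mathcal E,K}=M_{\mathcal E}/K.$$
For the bundle $\mathcal E_b$ over $\operatorname{Spd}k$ attached to an isocrystal $b$, these are the local Shimura varieties $M_b$ and $M_{b,K}$. Let $J_b$ be the automorphism group of $b$, and let $M_b^{\rm int}=\operatorname{Spd}k\times_{\mathrm{Bun}_G}\mathrm{Sht}_{\mathcal G}$. A *framing* is an isomorphism with $\mathcal E_b$, or with $b$.

**1.4. Basic Theorem.** *Assume that $G_{\mathbb Q_p}$ is quasi-split, and let $b$ be basic. Over a finite extension $F$ of $\breve E$, the space $\mathrm{Sh}_\infty\times_{\mathrm{Bun}_G,\mathcal E_b}\operatorname{Spd}k$ is isomorphic to $\mathcal I\times M_b$ for a profinite set $\mathcal I$. The isomorphism is over $M_b$ and is $G(\mathbb Q_p)$-equivariant, with trivial action on $\mathcal I$.*

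**1.5. Basic Theorem.** *There is an Igusa stack $\mathrm{Igs}$. It is proper over $\mathrm{Bun}_{G,\mu}$ and compatible with prime-to-$p$ Hecke operators.*

**1.6. Main Theorem.** *Let $\mathcal G$ be any parahoric model of $G_{\mathbb Q_p}$, and let $K=\mathcal G(\mathbb Z_p)$.*

**1)** *There is a normal, flat, projective $O_{\breve E}$-scheme $\mathscr S$ with generic fibre $\mathrm{Sh}_K$ such that the isomorphism of 1.5 extends to*
$$\mathscr S^\diamond\simeq\mathrm{Igs}\times_{\mathrm{Bun}_G}\mathrm{Sht}_{\mathcal G}.$$

**2)** *The scheme $\mathscr S$ is defined over $O_E$. Its completion at any $k$-point is isomorphic, together with its shtuka, to a completion of some $M_b^{\rm int}$. Prime-to-$p$ Hecke operators extend to finite étale maps. Hence the conditions of [PR, Conj. 4.2.2] hold over $O_{\breve E}$. If $\mathcal G$ is reductive, then $\mathscr S$ is smooth.*

The principal assertion is 1), and 2) is deduced from it. Part 2) concerns one formal neighbourhood at a time. Part 1) says that, over any perfectoid base, every shtuka with the same $G$-bundle as a given point of $\mathscr S$ comes from a canonical second point. The base may cross Newton strata, and the parahoric, the untilt and the characteristic may all change. We do not treat non-compact Shimura varieties.

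**1.7. On contents.** In §2 we prove a maximum principle for $\pi$. In §3 we deduce 1.4 from a simple connectedness property of the basic period domain. In §4 we continue the resulting uniformization analytically from the basic locus to all of $\mathrm{Sh}_\infty$. In §5 we map an integral alteration to the fibre product. In §6 we contract that alteration.

**1.8. More on literature.** After [Va], models of abelian type were constructed at hyperspecial level in [Ki], [KM], and at parahoric level in [PR], [DHKZ1], [DY]. Hyperspecial levels are treated in [MY] for preabelian type and $p>2$, and in [BST], [MY] for arbitrary type and all sufficiently large $p$.

Igusa stacks, with the integral diagram, were constructed in [Zh] for PEL data and in [DHKZ2] for Hodge type. The generic diagram for abelian type is in [DHKZ3]. These constructions start from abelian varieties and from known integral models. Work of Lee and Madapusi on Igusa stacks for the hyperspecial models of [MY] is announced there. We go in the opposite direction, from the Igusa stack to the model.

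The description of an Igusa stack by a map $\Theta$, as in 4.3, is due to Kim [Kim]. Lemma 2.3.1 follows the approximation of Hodge–Tate coordinates in [Sc2], and §4 is in the spirit of Dwork's transfer principle. The totally real base change in 4.6 goes back to Borovoi. The induction in 6.4 is modelled on [Ke] and [BS], and the sections in 6.3 are variants of generalized Hasse invariants.

## §2. Preliminaries

**2.1. Results used repeatedly.**

**(a)** The $p$-adic local system on $\mathrm{Sh}_K$ is de Rham. Its de Rham realization is the standard principal bundle $(P,\nabla,\mathrm{Fil})$, whose Kodaira–Spencer map is an isomorphism [DLLZ]. For $x\in\mathrm{Sh}_\infty(S)$, the restriction of $\mathcal E_x$ to $B_{\rm dR}^+(S^\sharp)$ is the value at $x$ of the crystal $(P,\nabla)$ [Sc1, §7].

**(b)** The space $M_{\mathcal E,K}$ is étale over the bundle of flags of type $\mu$ in $\mathcal E|_{\mathcal Y_S}$ [SW, §23.3]. The image $\Omega_b$ of $M_{b,K}$ in the flag variety is geometrically connected [GL].

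**(c)** For a Berkovich point $x$ over $C$, let $d(x)$ be its residual transcendence degree. Non-basic points of $\mathrm{Fl}_C$ have $d(x)<d$ [CS, Prop. 4.2.23]. For $b$ basic, the points at which the modification of $\mathcal E_b$ is $\mathcal E_{b'}$ have $d(x)\le d-\langle2\rho,\nu_{b'}\rangle$ [CFS, Prop. 5.3].

**(d)** A line bundle on a projective $O_F$-scheme is semiample if it is so on both fibres [Wi]. In characteristic $p$, a nef line bundle is semiample if it is so on the union of the subvarieties on which it is not big [Ke].

**(e)** Let $f$ be a proper surjection with connected geometric fibres between perfections of $k$-schemes of finite type. Then $f^*$ is fully faithful on vector bundles. Its image consists of the bundles that are trivial on geometric fibres [BS, §6].

**2.2. Models.** Let $V$ be a normal projective variety over a finite extension of $\breve E$. A *model over $V$* is a normal, flat, projective scheme over some $O_F$ whose generic fibre is a finite cover of $V$.

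The limit $V^+$ of the finite covers of $V$ is perfectoid. With $\overline O=O^+/O^{\circ\circ}$, the ringed space $(|V^+|,\overline O)$ is the limit of the perfect special fibres of the models. Sections of $\overline O$ and of $O^\times/O^{+\times}$ satisfy v-descent and are locally defined at a finite stage. This gives two facts.

(i) An invertible $O^+$-lattice on $V^\diamond$ in an algebraic line bundle comes from a line bundle on a model.

(ii) A morphism from $(|T|,\overline O)$ to a perfectly finitely presented scheme, given functorially in $T\to V^\diamond$, comes from the perfect special fibre of a model. The same holds for sections of the reduction of a lattice as in (i).

**2.3. The line bundle $\lambda$.** Fix a faithful representation $\Lambda$ of $G_{\mathbb Q_p}$ with trivial determinant, and put $\lambda=\bigotimes_j\det(\mathrm{gr}^jP(\Lambda))^{j}$. This line bundle is ample on $\mathrm{Sh}_K$. It comes from $[\mathrm{Fl}/G(\mathbb Q_p)]$ and is, up to a Tate twist, ample on $\mathrm{Fl}$.

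Let $z_0,\dots,z_r$ be a basis of the sections on $\mathrm{Fl}$ of a very ample power of $\lambda$. Put $U_j=\{|z_i|\le|z_j|\text{ for all }i\}$.

**2.3.1. Lemma.** *For $K$ small there are $N\ge1$, $\epsilon<1$, and sections $\sigma_i$ of a power of $\lambda$ on $\mathrm{Sh}_K$, defined over a finite extension, such that $|\sigma_i-z_i^N|\le\epsilon\max_j|z_j|^N$ on $\mathrm{Sh}_\infty$. In particular, $\pi^{-1}(U_j)/K$ is affinoid.*

*Proof:* For $K$ small, the lattice spanned by the $z_i$ and the reductions $\bar z_i$ are $K$-invariant. By 2.2 they come from a line bundle on a model and from generating sections on its perfect special fibre. This line bundle is semiample by 2.1 (d).

Contract the model so that the line bundle becomes ample. Powers of the $\bar z_i$ descend to the new special fibre, and further powers lift by Serre vanishing. The norms of these lifts to $\mathrm{Sh}_K$ are the required $\sigma_i$. They define a finite map to $\mathbb P^r$, and $\pi^{-1}(U_j)/K$ is the preimage of the $j$-th standard polydisc. ∎

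**2.4. Lemma (maximum principle).** *Let $U\subset U_{j,C}$ be a rational subset which is a closed polydisc. Let $T$ be an affinoid perfectoid, pro-finite-étale cover of $\pi^{-1}(U)$. Then every function on $T$, or on any other untilt of $T^\flat$, attains its maximum above the Gauss point of $U$.*

*Proof:* The assertion is invariant under tilting. We may assume that $T$ maps to the universal cover of the affinoid $\pi^{-1}(U_j)/K$. Then $T$ is a limit of smooth affinoids $V_n$ of dimension $d$, and $\bigcup O(V_n)$ is dense in $O(T)$.

For large $n$, approximate the coordinates of $U$ modulo $p$ by functions on $V_n$. This gives a map $V_n\to U$. Consider a continuous valuation of $O(V_n)$ which is at most $1$ on $O_C$ and on these functions. It defines a point of the proper space $\mathrm{Sh}_K$, and its image under $\pi$ lies in $U$. So it is a point of $V_n$.

Thus $V_n\to U$ is proper, hence finite. The Shilov boundary of $V_n$ therefore lies above the Gauss point. ∎

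By 2.1 (c), the Gauss point of $U$ is basic.

## §3. Proof of 1.4

Let $G_{\mathbb Q_p}$ be quasi-split and let $b$ be basic. Put $J=J_b(\mathbb Q_p)$ and $Z=\mathrm{Sh}_\infty\times_{\mathrm{Bun}_G}\operatorname{Spd}k$. Then $Z/K$ is a $J$-torsor over the open basic locus of $\mathrm{Sh}_K$. The map $q:Z/K\to M_{b,K}$ is proper and $J$-equivariant. Put $Q=Z/G(\mathbb Q_p)$; it maps to $\Omega_b$.

By a *covering* we mean a map which, over each quasi-compact open subset, is a limit of finite étale covers.

**3.1. Proposition.** *The map $Q_C\to\Omega_{b,C}$ is a covering. Over each quasi-compact open subset, a small open subgroup of $J$ has finitely many orbits on its connected components.*

*Proof:* **Step 1.** Let $V\subset M_{b,K}$ be quasi-compact open. Let $J_1\subset J$ be a torsion-free compact open subgroup stabilizing $V$. Then $q^{-1}(V)$ is a $J_1$-torsor over a quasi-compact rigid space $D$ which is étale over $\mathrm{Sh}_K$.

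At a classical point of $D$ the Galois representation is potentially semistable with basic isocrystal, hence potentially crystalline. So the monodromy of the torsor at that point is finite, and therefore trivial.

After a finite extension, $D$ has an étale cover by the generic fibre of a strictly semistable formal scheme [Ha]. A finite cover which ramifies along the special fibre is non-split at some classical point [KS, Lemma 2.4]. By purity of the branch locus, our torsor extends over the semistable formal scheme.

By Raynaud's flattening theorem, a blow-up of that formal scheme is a quasi-finite flat cover of a normal formal model $\mathfrak D$ of $D$. The inertia groups of the torsor over $\mathfrak D$ are thus finite, hence trivial. So $q^{-1}(V)$ is the generic fibre of a pro-finite-étale $J_1$-torsor $\mathfrak D_\infty\to\mathfrak D$.

**Step 2.** Derivations on $D$ extend to bounded derivations on $q^{-1}(V)$. The framing trivializes $P$ there. This trivialization is horizontal: we may check this on small discs around classical points, where the torsor splits, and there it is the functoriality of the de Rham realization. So the differential of the period map $q^{-1}(V)\to\Omega_b$ is the Kodaira–Spencer isomorphism.

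The vector fields defined by $\operatorname{Lie}J$ therefore lift uniquely to bounded derivations. Shrink $J_1$ and exponentiate them. We get an action $a$ of $J_1$ on $\mathfrak D_\infty$ which is trivial modulo $p$, makes $q$ equivariant, and satisfies $j\,a(j')j^{-1}=a(jj'j^{-1})$. Then
$$j*z=a(j)^{-1}jz$$
is an action which preserves the fibres of $q$.

Modulo $p$ the action $*$ is the original one. Hence $\mathfrak D_\infty$ is a torsor for $*$ over a formal scheme of finite type. The generic fibre of this quotient is étale over $V$, and proper because $q$ is. The same holds for all open subgroups of $J_1$, so $q^{-1}(V)$ is a limit of finite étale covers of $V$.

On the quasi-compact overlap of two charts $V\to\Omega_b$, the two actions $*$ agree on an open subgroup, as they come from the same derivations. So the construction descends to quasi-compact open subsets of $\Omega_b$. Finally, $a$ acts trivially on connected components, which gives the last assertion. ∎

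**3.2. Lemma.** *Every covering of $\Omega_{b,C}$ is constant.*

*Proof:* Constancy can be checked after enlarging $C$, so we assume $|C^\times|=\mathbb R_{>0}$. Open subsets are meant in the sense of Berkovich.

**(i)** Call an open subset of a smooth space of dimension $n$ *fat* if it contains all points with $d(x)=n$. In a connected smooth space these points form a path connected set. Indeed, by [Te] it suffices to treat the generic fibre of a connected strictly semistable formal scheme. There the skeleton is connected and consists of such points, and the retraction onto the skeleton moves such a point through such points.

So fat subsets of connected smooth spaces are connected. Applying this to finite étale covers, we see that a covering is constant if it is constant over a fat subset.

**(ii)** Let $O\subset(\mathbb P^1)^n$ be open and contain all points with $d(x)\ge n-1$. We show that its coverings are constant. For $n=1$ we have $O=\mathbb P^1$.

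For $n>1$, the set $O_1=\{y:\mathbb P^1\times y\subset O\}$ is fat in $(\mathbb P^1)^{n-1}$. Over $\mathbb P^1\times O_1$ a covering is pulled back from $O_1$. The slice of $O$ over a geometric point above the Gauss point of the first factor satisfies the hypothesis for $n-1$, and it contains the base change of $O_1$. By induction the covering is constant over $\mathbb P^1\times O_1$. By (i) it is constant over $O$.

**(iii)** Outside $\Omega_b$ the modification is $\mathcal E_{b'}$, with $b'$ non-basic and of trivial Kottwitz invariant. Such a $b'$ comes from $G^{\rm sc}$. As $G_{\mathbb Q_p}$ is quasi-split, $\langle\rho,\nu_{b'}\rangle$ is the sum of the pairings of $\nu_{b'}$ with the Galois orbit sums of fundamental weights. All these pairings are non-negative. Those belonging to simple roots not orthogonal to $\nu_{b'}$ are positive integers. By 2.1 (c), $\Omega_b$ thus contains all points with $d(x)\ge d-1$.

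Choose a birational map $\phi$ from $(\mathbb P^1)^d$ to the flag variety. Choose $g\in G(C')$ lying over a point of $G_C$ with $d(g)=\dim G$. Counting transcendence degrees in $G\times(\mathbb P^1)^d$ shows that $(g\phi)^{-1}(\Omega_{b,C'})$ satisfies the hypothesis of (ii). So a covering of $\Omega_{b,C'}$ is constant on a fat subset, hence constant. ∎

**3.3. End of the proof of 1.4.** Let $C$ be the completed algebraic closure of $\breve E$. By 3.1 and 3.2 we have $Q_C=\mathcal I\times\Omega_{b,C}$, and $J$ has finitely many orbits on $\mathcal I$, all open.

Each orbit has open image in $\mathrm{Sh}_{K,C}$, so it meets the fibre over a classical point. That point is potentially crystalline. So the orbit contains an element fixed by an open subgroup of $\operatorname{Gal}(C/\breve E)$.

The Galois action commutes with $J$. Hence some $\operatorname{Gal}(C/F)$ acts trivially on $\mathcal I$, and the decomposition descends to $F$. ∎

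## §4. Proof of 1.5

Until 4.6, let $G_{\mathbb Q_p}$ be quasi-split. Take $F$ as in 1.4 and Galois over $\breve E$. Until 4.5, we extend scalars to $F$ in $\mathrm{Sh}_K$, $\mathrm{Fl}$ and $M_{\mathcal E}$.

**4.1. Germs.** A point $x\in\mathrm{Sh}_\infty(S)$ gives a tautological section $m_x$ of $M_{\mathcal E_x}$. By 2.1 (b), the completion of $M_{\mathcal E_x,K}$ along $m_x$ is locally $\operatorname{Spf}B_{\rm dR}^+(S^\sharp)[[t_1,\dots,t_d]]$.

By 2.1 (a), there is a unique $F$-morphism $\hat\theta_x$ from this completion to $\mathrm{Sh}_K$ which extends $x$ and pulls the Hodge filtration back to the universal flag in $\mathcal E_x$. We call it the *germ* of $x$. It commutes with base change in $S$.

If $x$ is basic, the slice $\{i\}\times M_b$ of 1.4 through $x$ gives a map $\theta_x:M_{\mathcal E_x}\to\mathrm{Sh}_\infty$. Its germ is $\hat\theta_x$, because $M_{b,K}\to\mathrm{Sh}_K$ is a morphism of rigid spaces over $F$ which respects the local systems.

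**4.2. Key Proposition.** *For every $x\in\mathrm{Sh}_\infty(C)$ there is a unique $G(\mathbb Q_p)$-equivariant map $\theta_x:M_{\mathcal E_x}\to\mathrm{Sh}_\infty$ over $\mathrm{Fl}$ with germ $\hat\theta_x$ at every level.*

*Proof:* Choose a framing of $\mathcal E_x$, so that $M_{\mathcal E_x,K}=\mathcal Y_{C^\flat}\times_FM_{b,K}$. This space is locally noetherian and regular. So a function on a connected open subset is determined by one Taylor expansion.

Let $M_K^0$ be the component of $m_x$, and let $M^0=\varprojlim M_K^0$. By 2.1 (b), $M^0$ is a torsor over $\mathcal Y_{C^\flat}\times\Omega_b$ under a closed subgroup $G^0\subset G(\mathbb Q_p)$. This gives uniqueness, and it remains to construct a $G^0$-equivariant map on $M^0$. We may assume that $C$ has a countable dense subset.

**Step 1: spreading out.** Let $U\subset\mathrm{Fl}_C$ be a small polydisc around $\pi(x)$, and let $(S,s_0)$ be its pointed universal pro-finite-étale cover. As $U$ shrinks, the limit of the spaces $S$ is $s_0$. Let $\mathcal E$ be the $G$-bundle over $S$.

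Fix a large interval $I$ and a large quasi-compact open $B\subset M_{b,K}$. For $U$ small, the trivialization of $\mathcal E$ at $s_0$ extends over $\mathcal Y_{S,I}$. We modify it by a section of a unipotent radical, equal to $1$ at $s_0$, so that the Hodge filtration along the leg becomes constant.

Using 2.1 (b), we shrink $U$ again so that the period map of $B$ lifts to a map
$$\mathcal Y_{S,I}\times_FB\to M_{\mathcal E,K}.\tag{1}$$
It is the inclusion at $s_0$, and it sends the constant section through $m_x$ to the tautological section.

Let $T$ be an affinoid perfectoid, pro-finite-étale cover of $\mathrm{Sh}_\infty\times_{\mathrm{Fl}}S$, and lift $x$ to $T$. Let $T'$ be the fibre of $T$ over a geometric point above the Gauss point of $U$. By 2.4, the map $O(T^\flat)\to O(T'^\flat)$ is an isometry.

**Step 2: continuation.** The quotient $O(T'^\flat)/O(T^\flat)$ is a Banach space of countable type over $C^\flat$. So it has bases $(e_n)$ that are as close to orthogonal as we wish.

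For each Gauss norm, Teichmüller lifting is additive up to a relative error bounded by the norm of a uniformizer of $F$. Successive approximation therefore gives
$$B_I(T')=B_I(T)\oplus\widehat{\bigoplus}_nB_I(C^\flat)[e_n].\tag{2}$$

Let $\sigma\in H^0(\mathrm{Sh}_K,\lambda^l)$. The space $T'$ is basic. So 1.4 and (1) give a map $\mathcal Y_{T',I}\times B\to\mathrm{Sh}_K$. Let $f_\sigma$ be the pull-back of $\sigma$; here $\lambda$ is pulled back from $B$.

The Taylor expansion of $f_\sigma$ along the tautological section is given by the germ, and the germ is defined over $T$. Hence the coefficients of the $[e_n]$ in $f_\sigma$ have zero Taylor expansion at $m_x$. They vanish on the connected component of $m_x$ in $\mathcal Y_{C^\flat,I}\times B$. Over that component, $f_\sigma$ is thus defined over $T$.

Specialize at $x$, and let $I$ and $B$ grow. We find that $\hat\theta_x^*\sigma$ extends to a section $\theta_x^*\sigma$ on $M_K^0$. The rule $\sigma\mapsto\theta_x^*\sigma$ is a ring homomorphism and is compatible with changes of $K$.

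**Step 3: the remaining properties.** Let $m$ be a geometric point of $M^0$. After enlarging $C$, it is defined over $C^\flat$. By (1) it spreads to a section $m_S$ of $M_{\mathcal E,K}$.

Suppose the image of $m$ in $\mathrm{Fl}$ lies in $U_j$. For small $K$ and $U$, so does that of $m_S$. The inequalities
$$|f_{\sigma_i}(m_S)-z_i^N|\le\epsilon|z_j|^N$$
hold above the Gauss point by 2.3.1. By 2.4 they hold on all of a pro-finite-étale cover of $T$. So the $f_\sigma(m_S)$ have no common zero, and they define a map $\Theta_m:T\to\pi^{-1}(U_j)/K$. In particular the sections $\theta_x^*\sigma$ define $\theta_x:M^0\to\mathrm{Sh}_\infty$.

Given $\eta>0$, shrink $K$ and $U$ so that the $z_i/z_j$ vary by at most $\eta$ along $m_S$. Apply 2.4 to the functions $\pi^*(z_i/z_j)-(z_i/z_j)(m)$ on the cover $\Theta_m^*\mathrm{Sh}_\infty$ of $T$. It shows that $\pi(\theta_x(m))$ is within $\eta$ of the image of $m$. So $\theta_x$ is a map over $\mathrm{Fl}$.

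Finally let $g\in G^0$. At any given level, the maps $\Theta_{mg}$ and $\Theta_mg$ agree above the Gauss point. They are defined by sections of a line bundle coming from $S$, so they agree by 2.4. Hence $\theta_x(mg)=\theta_x(m)g$. ∎

**4.3. Proposition.** *The rule $\Theta(x,m)=\theta_x(m)$ is a morphism $\mathrm{Sh}_\infty\times_{\mathrm{Bun}_G}\mathrm{Fl}\to\mathrm{Sh}_\infty$.*

*Proof:* The target is separated. So it suffices to realize the rule at level $K$ over a product of points $T$ carrying a pair $(x,m)$.

Let $t$ be a closed point of $T$. Translating by $G(\mathbb Q_p)$, assume that $m(t)$ lies in the component $M^0$ for $x(t)$. Choose $I\Subset I'$ and $B\Subset B'$ such that $m_x(t)$ and $m(t)$ lie in one component of $\mathcal Y_{t,I}\times B$. As in Step 1 above, after shrinking $T$ around $t$ we have a map $\mathcal Y_{T,I'}\times B'\to M_{\mathcal E_x,K}$, and both sections lift to $\mathcal Y_{T,I}\times B$.

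Give $\lambda$ a norm coming from $[\mathrm{Fl}/K]$. At each principal point $t_i$, the section $\theta_{x(t_i)}^*\sigma$ is bounded by $\sup|\sigma|$. A uniformly bounded family on the spaces $\mathcal Y_{t_i,I'}\times B'$ defines a section $f_\sigma$ on the smaller space $\mathcal Y_{T,I}\times B$.

The expansion of $f_\sigma$ along $m_x$ is given by the germ, as this holds at the principal points. Hence $f_\sigma(m)(t)=\sigma(\theta_{x(t)}(m(t)))$. Near $t$, the $f_\sigma(m)$ thus define a map to $\mathrm{Sh}_K$ with the right values at $t$ and at the principal points. These local maps glue, since they agree at the principal points. ∎

**4.4. The Igusa stack over $F$.** We have $\Theta(x,m_x)=x$. We claim that also
$$\Theta(\Theta(x,m),m')=\Theta(x,m').$$
Spread $m$ and $m'$ as in Step 3 of 4.2. By 4.3, both sides become morphisms on a pro-finite-étale cover of $T$. They agree above the Gauss point by 1.4, hence everywhere by 2.4.

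Thus $\Theta$ is a descent datum for $\pi$ along $\mathrm{Fl}_F\to\mathrm{Bun}_{G,\mu}$. It defines a stack $\mathrm{Igs}$, proper over $\mathrm{Bun}_{G,\mu}$, with $\mathrm{Sh}_{\infty,F}=\mathrm{Igs}\times_{\mathrm{Bun}_G}\mathrm{Fl}_F$. By the uniqueness in 4.2, it is compatible with prime-to-$p$ Hecke operators.

Put $\mathrm{Ig}^b=\mathrm{Igs}\times_{\mathrm{Bun}_G,\mathcal E_b}\operatorname{Spd}k$. A point of $M_b(C)$ identifies $\mathrm{Ig}^b\times\operatorname{Spa}C^\flat$ with a fibre of $\pi$. By 2.3.1, bounded functions separate the points of this fibre.

**4.4.1. Lemma.** *For $F'$ finite over $\breve{\mathbb Q}_p$, every map $\operatorname{Spd}F'\to\mathrm{Ig}^b$ factors through $\operatorname{Spd}k$.*

*Proof:* The space $\operatorname{Spd}F'\times\operatorname{Spa}C^\flat$ is the quotient of a punctured perfectoid open disc by an open subgroup of $\mathbb Z_p^\times$, via the cyclotomic tower. Bounded functions extend over the puncture, and the invariant ones are constant. ∎

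**4.5. Descent to $\breve E$.** By uniqueness, $\gamma\in\operatorname{Gal}(F/\breve E)$ acts on $\mathrm{Igs}$ over $\mathrm{Bun}_G$. We must show that it acts trivially.

It induces an $F$-linear automorphism $\gamma\times\mathrm{id}$ of each $\mathrm{Sh}_{K,F}$. This automorphism respects the local system, hence the germs. If it fixes a point of $\mathrm{Sh}_\infty$, it is therefore the identity on the component of that point.

Let $T_p$ be the centralizer of a maximal split torus of $G_{\mathbb Q_p}$. The dominant representative of $\mu$ in $T_p$ is defined over $E$. By weak approximation there is a special point $(T,h)$ with $T_{\mathbb Q_p}$ conjugate to $T_p$. By prescribing $T$ at auxiliary primes, we may also arrange that the absolute Galois group of the reflex field acts on $X_*(T)$ through a group containing the Weyl group.

The reflex field of $(T,h)$ then has a prime, above the chosen one, with completion $E$. By the reciprocity law, the corresponding special point gives an $\breve E$-point of $[\mathrm{Sh}_\infty/G(\mathbb Q_p)]$ whose Galois representation is a reflex norm, hence crystalline.

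We obtain a Galois equivariant map $\operatorname{Spd}F\to\mathrm{Ig}^b$. It is constant by 4.4.1, so $\gamma$ fixes its value. The same holds for all $G(\mathbb A_f)$-translates of the special point, and these meet every component. So $\gamma$ acts trivially, and $\mathrm{Igs}$ is an Igusa stack.

**4.6. The general case.** Choose a totally real field $L$ over which $G$ is quasi-split at the primes above $p$. Put $G'=Z(G)\cdot\operatorname{Res}_{L/\mathbb Q}G_L^{\rm der}$. The diagonal gives an embedding $(G,X)\subset(G',X')$. The datum $(G',X')$ satisfies (∗), and $G'_{\mathbb Q_p}$ is quasi-split.

Pass to the limit over the prime-to-$p$ levels. Each Shimura variety for $G$ embeds in one for $G'$ [De, 1.15]. For $x$ in the tower of $G$, the restriction of $\theta'_x$ to the component $M^0$ for $G$ has germ $\hat\theta_x$. So it lands in the tower of $G$. By equivariance, so does all of $M_{\mathcal E_x}$.

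Thus $\Theta'$ restricts to a descent datum for $G$. Dividing by $K^p$ proves 1.5. The end of 4.4, including 4.4.1, applies to $G$ as well. ∎

## §5. Crystalline applications

From now on $K=\mathcal G(\mathbb Z_p)$. We take $\Lambda$ to come from a closed embedding $\mathcal G\subset GL(\Lambda)$ with quasi-affine quotient.

**5.1. Lemma.** *Let $j$ be an automorphism of a geometric point of $\mathrm{Igs}$, with $G$-bundle $\mathcal E$. If $j$ generates a relatively compact subgroup of $\operatorname{Aut}(\mathcal E)$, then $j=1$.*

*Proof:* The point gives a map $\theta:M_{\mathcal E}\to\mathrm{Sh}_\infty$, and its automorphisms $j'$ satisfy $\theta\circ j'=\theta$. Fix a leg and $m\in M_{\mathcal E}(C)$. At level $K$, the map $\theta$ is étale at $m$.

If $j'$ is close to $1$, we get $j'm=mg$ with $g\in K$ and $\theta(m)g=\theta(m)$. Then $g=1$, and so $j'=1$. Thus the automorphism group is discrete, and $j$ has finite order. After conjugation, $j\in J_b(\mathbb Q_p)$.

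In the limit over the prime-to-$p$ levels we have $\theta\circ j=\theta\cdot h$ with $h\in K^p$. This identity passes to $G'$, so we may assume that $G_{\mathbb Q_p}$ is quasi-split.

Let $T\subset J_b$ be a maximal torus containing $j$. By [KMS, Cor. 1.1.17], it has a cocharacter in the class prescribed by $\mu$ whose Galois average is $\nu_b$. The corresponding modification of $\mathcal E_b$ is $T$-stable. It is semistable with trivial Kottwitz invariant, hence trivial.

So $jm=mg$ for some $m$, where $g\in G(\mathbb Q_p)$ has the same order as $j$. The element $(g,h^{-1})$ fixes a point of the full Shimura tower. It is therefore conjugate to an element of $G(\mathbb Q)$. That element has finite order, and $h$ is neat, so it is trivial. ∎

**5.2. Proposition.** *At every point of $\mathrm{Sh}_K$ with values in a finite extension $L$ of $E$, the Galois representation $\rho$ is crystalline.*

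*Proof:* Suppose first that $\rho$ has reductive Zariski closure. Its adjoint representation has Hodge–Tate weights in $\{-1,0,1\}$. So the part of slope $-1$ of $D_{\rm pst}(\operatorname{Ad}\rho)$ is killed by $\operatorname{ad}N$ and is weakly admissible. It is therefore a direct summand. The operator $N$ lies in this summand, and it lies in the image of $\operatorname{ad}N$ by Jacobson–Morozov. Hence $N=0$.

In general, choose a cocharacter $\nu$ such that the representations $\nu(p)^n\rho\,\nu(p)^{-n}$ converge to some $\rho'$ with reductive Zariski closure. After enlarging $L$, they take values in $K$. They occur at Hecke translates $x_n\in\mathrm{Sh}_K(L)$ of our point.

The set $\mathrm{Sh}_K(L)$ is compact. So a subsequence of $(x_n)$ converges to a point with representation $\rho'$. Points near a potentially crystalline point are potentially crystalline [Sh, Thm. 9.2]. Hence $\rho$ is potentially crystalline.

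Let $F'/\breve L$ be a Galois extension over which $\rho$ is crystalline. The comparison isomorphism gives a map $\operatorname{Spd}F'\to\mathrm{Ig}^b$, which is constant by 4.4.1. So inertia acts on $D_{\rm pst}(\rho)$ through a finite group of automorphisms of a point of $\mathrm{Igs}$. By 5.1 this action is trivial. ∎

**5.3. An alteration.** By [dJ1] there is a projective, strictly semistable scheme $\mathfrak X$, over the integers of a finite extension of $E$, whose generic fibre is an alteration of $\mathrm{Sh}_K$.

A local system on $\mathfrak X_\eta$ which is semistable at all classical points is associated with a log $F$-isocrystal on the special fibre [GY, Thm. 1.1]. This association respects tensor products [DLMS].

The residue along a component is horizontal. At a smooth point it is, up to a non-zero scalar, the monodromy operator of a lift. So it vanishes by 5.2. The connection thus has no poles, and we get a convergent $F$-isocrystal $\mathcal D$ with $G$-structure.

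We extend the residue field to $k$ and call the base ring $O_F$. Evaluating $\mathcal D$ modulo a pseudo-uniformizer gives $\delta:\mathfrak X^\diamond\to\mathrm{Bun}_G$, which extends the given map on the generic fibre. Call two $T$-valued points of $\mathfrak X^\diamond$ *congruent* if they agree modulo some pseudo-uniformizer. Congruent points have canonically isomorphic images under $\delta$.

**5.3.1. Proposition.** *The map $\mathfrak X_\eta^\diamond\to\mathrm{Igs}$ extends to a lift $\mathfrak X^\diamond\to\mathrm{Igs}$ of $\delta$. The canonical isomorphisms attached to congruent points lift to $\mathrm{Igs}$.*

*Proof:* Let $x_1$, $x_2$ be congruent geometric points, defined over two untilts of $C^\flat$ of characteristic $0$. Choose a section of the residue field $k'$ of $C^\flat$. Then $x_1$ and $x_2$ lie in the tube $D$ of one point of $\mathfrak X(k')$. This tube is smooth and geometrically connected.

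The isocrystal is constant on $D$, so we get a map $q:D\to M_{b,K}$. Since the framing is horizontal, the map $\operatorname{Spa}C^\flat\times_{k'}D\to\mathrm{Sh}_K$ has the same germ at $x_1$ as $\theta_{x_1}\circ q$. So these two maps are equal. The same holds at all deeper levels, on the connected covers of $D$. Hence $x_1$ and $x_2$ define the same point of $\mathrm{Igs}$.

Over a product of points, every point of $\mathfrak X^\diamond$ is congruent to a point of characteristic $0$. To see this, choose an untilt in which $p$ is sufficiently small and solve the equation $t_1\cdots t_r=\varpi_F$ of a chart. This defines the lift v-locally. By what we have just shown, the local lifts agree at geometric points. They glue because $\mathrm{Igs}\to\mathrm{Bun}_G$ is separated. ∎

From now on, schemes of characteristic $p$ are replaced by their perfections. Shtukas over them are the same as Witt vector shtukas [PR, Thm. 2.3.8]. For an $F$-crystal $(N,\Phi)$ we write $\lambda(N)=\det(N:\Phi N)$ for the determinant line bundle of [BS, §5].

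**5.4. Proposition.** *There is a model $\mathfrak X'\to\mathfrak X$ over $\mathfrak X_\eta$ on which the generic shtuka extends, with $G$-bundle $\delta$. Let $\mathcal P$ be its restriction to the special fibre. Then $\lambda$ extends to a line bundle $\mathcal L$ on $\mathfrak X'$ whose special fibre is $\lambda(\mathcal P(\Lambda))$.*

*Proof:* Let $T=\operatorname{Spa}(R,R^+)\to\mathfrak X_\eta$ be a product of points. The shtuka and the value of $\mathcal D$ glue to a $\mathcal G$-torsor on the punctured spectrum of $W(R^{\flat+})$. By Anschütz's theorem, in its form for products of points ([An], [Gl]), this torsor extends uniquely to a torsor $\mathfrak M_T$ over $W(R^{\flat+})$. Its reduction to $W(R^+/R^{\circ\circ})$ is a lattice in $\mathcal D$, functorial in $T$.

In particular, the $G$-torsor underlying $\mathcal D$ is trivial over the stalks of $\overline O$ on $\mathfrak X_\eta^+$. By approximation, it is Zariski locally trivial on the special fibre of some model. The lattices are then locally maps to the Witt vector affine Grassmannian. By 2.2 (ii), they come from a lattice $\mathcal P$ on the special fibre of a model $\mathfrak X'$.

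The spaces $\operatorname{Spd}R^+$ form a v-cover of $\mathfrak X'^\diamond$. Over each of them, $\mathfrak M_T$ is a section of the separated map $\mathfrak X'^\diamond\times_{\mathrm{Bun}_G\times\operatorname{Spd}O_{\breve E}}\mathrm{Sht}_{\mathcal G}\to\mathfrak X'^\diamond$. At points of characteristic $0$ it is the given section. Points of characteristic $p$ factor through $R^+/R^{\circ\circ}$, so there it is $\mathcal P$. The sections therefore glue.

Put $M=\mathfrak M_T(\Lambda)$, let $\xi$ define the leg, and choose $c$ with $\xi^c\phi^*M\subset M$. The modifications $\xi^c\phi^*M+\xi^iM$ are vector bundles on the punctured spectrum. So they extend to finite projective modules $M_i$.

Each $M_i/M_{i+1}$ is killed by $\xi$ and has projective dimension at most one, so it is a finite projective $R^+$-module. The tensor product of their determinants is a lattice in $\lambda$ which reduces to $\lambda(\mathcal P(\Lambda))$. Now apply 2.2. ∎

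At a rank one point, $\mathfrak M_T$ is determined by the shtuka [SW, Thm. 14.1.1]. So the norm on $\lambda$ defined by $\mathcal L$ comes from $\mathrm{Sh}_K$. It is invariant under Galois conjugation over $E$ and under prime-to-$p$ Hecke operators.

## §6. Proof of 1.6 and complements

Put $\mathscr F=\mathrm{Igs}\times_{\mathrm{Bun}_G}\mathrm{Sht}_{\mathcal G}$. By 5.3.1 and 5.4 we have a map $u:\mathfrak X'^\diamond\to\mathscr F$. Let $\overline{\mathfrak X}$ be the special fibre of $\mathfrak X'$.

**6.1. Lemma.** *The stack $\mathscr F$ is a separated v-sheaf over $\operatorname{Spd}O_{\breve E}$, and $u$ is a v-cover.*

*Proof:* In local bases, an isomorphism $g$ between two given shtukas satisfies $\phi(g)=AgB^{-1}$ with $A$, $B$ fixed. So its Gauss norm at a radius beyond the leg satisfies $|g|^p\le c|g|$. Isomorphisms at the principal points of a product of points therefore assemble, and the diagonal of $\mathrm{Sht}_{\mathcal G}$ is proper.

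As $\mathrm{Igs}\to\mathrm{Bun}_G$ is separated, the diagonal of $\mathscr F$ is proper too. The automorphism group of a shtuka at a geometric point is compact. So by 5.1 this diagonal is injective.

It follows that $u$ is proper, and its image contains the generic fibre. Every geometric point of $\mathscr F$ lies in the image of some $\operatorname{Spa}C^\flat\times M_b^{\rm int}$. In that space the generic fibre is dense ([PR, Prop. 3.4.1], [Gl]). So $u$ is surjective. ∎

For points $z$, $z'$ of $\overline{\mathfrak X}$ with values in an algebraically closed field $k'$, write $z\sim z'$ if $u(z)=u(z')$ in $\mathscr F(\operatorname{Spd}k')$.

**6.2. Lemma.** *The relation $\sim$ is constructible. Its classes are closed, and $\mathcal P$ and $u$ are constant on each class.*

*Proof:* Let $C$ be the completed algebraic closure of $\breve E$. Consider $z\in\overline{\mathfrak X}(R_0)$, with $R_0$ perfect, and a framing $\beta$ of $\mathcal D_z$. They give a map $\operatorname{Spd}R_0\to\mathrm{Ig}^b$.

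The separating functions of 4.4 pull back to elements of $W(R_0)\widehat\otimes C$. Expand these in a Banach basis of $C$ over $\breve{\mathbb Q}_p$, and then in Witt components. We obtain elements $a_i(z,\beta)\in R_0$, functorial in $R_0$. Two pairs give the same map to $\mathrm{Ig}^b$ if and only if all the $a_i$ agree.

Over a Newton stratum $\overline{\mathfrak X}^b$, the framings form a pro-étale $J_b(\mathbb Q_p)$-torsor [FS, Thm. I.2.1]. So over $\overline{\mathfrak X}^b\times\overline{\mathfrak X}^b$ the scheme $\operatorname{Isom}(\mathcal P_z,\mathcal P_{z'})$ is closed and quasi-compact in a locally profinite cover. It is therefore integral over the base.

The $a_i$ cut out the isomorphisms that lift to $\mathrm{Igs}$, and by 5.1 there is at most one at each point. Hence $\sim$ is closed in $\overline{\mathfrak X}^b\times\overline{\mathfrak X}^b$, and its graph carries an isomorphism of the two pull-backs of $u$.

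It remains to show that the Newton polygon is constant on a smooth projective curve which generically maps into a class. On a dense open subset of the curve, the part of smallest slope of each $\wedge^i\mathcal D(\Lambda)$ is a constant sub-$F$-isocrystal. Restriction of $F$-isocrystals from $k'[[t]]$ to $k'((t))$ is fully faithful [dJ2, Thm. 1.1]. So that slope also occurs at the missing points, and the polygon does not jump. ∎

**6.3. Lemma.** *The line bundle $\mathcal L$ is nef on $\overline{\mathfrak X}$. It is big on every irreducible closed $Z\subset\overline{\mathfrak X}_{k'}$ in which the generic class is finite.*

*Proof:* We write line bundles additively.

**Step 1.** *For every $F$-crystal $N$ on a projective scheme, $\lambda(N)$ is nef.* We may work on a smooth curve. As $\det(N/p)$ has degree $0$, we may assume that $p^cN\subset\Phi N\subset N$.

The generic lattices $\Phi^nN+p^iN$, for $0\le i\le cn$, extend to a chain of lattices $N_i$, because the spaces of lattice chains are proper. Each $N_i/N_{i+1}$ is generically a quotient of $N/p$. So its degree is bounded below independently of $i$ and $n$. Hence
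$$(1+p+\dots+p^{n-1})\deg\lambda(N)\ge-c'n\quad\text{for all }n,$$
and $\deg\lambda(N)\ge0$.

Apply this to the kernel of $N\to V$, where $V$ is a quotient bundle of $N/p$. We find that
$$\lambda(N)+(p-1)\det V\ \text{ is nef.}\tag{3}$$

**Step 2.** We may replace $Z$ by normal alterations. Let $Z^\circ$ be its open Newton stratum. We may assume that the complement is the support of an effective Cartier divisor $\partial$. *Then $\mathcal L-\epsilon\partial$ is pseudo-effective for some $\epsilon>0$.*

Put $N=\mathcal P(\Lambda)$. The Hodge polygon of $\Phi^n$, divided by $n$, tends to the Newton polygon [Ka, 1.4]. Take $n$ large. Then each break $j$ of the generic Newton polygon is a break of the generic Hodge polygon of $\Phi^n$, say of height $h_j$. Moreover, along each component of $\partial$ the Hodge polygon is higher at one of these breaks.

After a modification of $Z$, the reduction of $p^{-h_j}\wedge^j\Phi^n$ factors through a non-zero map $\det V_j\to\det S_j$. Here $V_j$ is a quotient bundle of $\phi^{n*}N/p$ and $S_j$ is a subbundle of $N/p$, both of rank $j$.

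The zero divisors $D_j$ of these maps cover $\partial$. By (3), applied to $N$ and to $\phi^{n*}N$, the class $\frac{1+p^n}{p-1}\mathcal L-D_j$ is nef. This proves the claim.

**Step 3.** As $Z^\circ$ is normal, the torsor of framings reduces to a compact group. On this pro-finite cover we have the functions $a_i$ and the map $g$ to the Witt vector affine Grassmannian defined by $N$. The fibres of $(g,(a_i)_i)$ lie in classes.

So on a finite cover of $Z^\circ$, the map $g$ and finitely many $a_i$ define a generically finite map. There $\mathcal L$ is $p-1$ times the pull-back of the determinant line bundle, which is ample [BS, Thm. 8.3]. Hence $\mathcal L+c\,\partial$ is big for large $c$. By Step 2, $\mathcal L$ is big. ∎

In particular, a curve has $\mathcal L$-degree zero if and only if it lies in a class.

**6.4. Proposition.** *The line bundle $\mathcal L$ is semiample on $\mathfrak X'$.*

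*Proof:* By 2.1 (d), it suffices to treat the closed subsets $W\subset\overline{\mathfrak X}$. We use induction on $\dim W$.

**Step 1.** Let $Z$ be the normalization of a component of $W$. If $\mathcal L$ is big on $Z$, it is semiample there by Keel's theorem and induction.

Otherwise the generic class in $Z$ has positive dimension, by 6.3. The components of the generic classes define a rational fibration. Flatten it to $\tilde Z\to Z'$, with $Z'$ normal and with connected fibres.

The nef bundle $\mathcal L$ is trivial on the generic fibre, hence numerically trivial on all fibres. So each fibre lies in a class, and $\mathcal L$ descends to $Z'$ by 2.1 (e).

The preimage in $\tilde Z$ of an ample divisor of $Z$ surjects onto $Z'$, and $\mathcal L$ is semiample on it by induction. Semiampleness descends along proper surjections onto normal varieties. So $\mathcal L$ is semiample on $Z'$, hence on $\tilde Z$, hence on $Z$.

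**Step 2.** Let $W^\nu\to T$ be the contraction defined by $\mathcal L$ on the normalization of $W$. The gluing $W^\nu\to W$ generates an equivalence relation on $T$. Each of its orbits lies in the image of a single class. By constructibility, these images are finite of bounded size.

So the relation is finite. It has a quotient $T'$, which is an algebraic space [Ko, Thm. 6]. The map $W^\nu\to T'$ descends to $W$, and the fibres of $W\to T'$ are connected and lie in classes. By 2.1 (e), $\mathcal L$ descends to $T'$. It is ample there because it is ample on $T$. ∎

**6.5. Proof of 1.6 1).** Let $A$ be the graded ring of sections of norm at most $1$ of the powers of $\lambda$ on $\mathrm{Sh}_K$. Characteristic polynomials show that the section ring $A'$ of $\mathcal L$ is integral over $A$. By 6.4, $A'$ is finitely generated, and hence so is $A$.

Put $\mathscr S=\operatorname{Proj}A$ and $\mathscr T=\operatorname{Proj}A'$. Then $\mathscr S$ is normal, flat and projective, with generic fibre $\mathrm{Sh}_K$. We have surjections $\mathfrak X'\to\mathscr T\to\mathscr S$. The first has connected fibres and the second is finite.

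Let $v:\mathfrak X'^\diamond\to\mathscr S^\diamond$ be the composite. Both $u$ and $v$ are v-covers of separated v-sheaves. So it suffices to show that they identify the same pairs of geometric points. This is clear in characteristic $0$.

**Step 1: $u$ is constant on the fibres of $v$.** By 6.1, $u$ identifies the pairs in the closure of the generic fibre of $\mathfrak X'\times_{\mathscr S}\mathfrak X'$. This closure surjects onto $\mathscr T\times_{\mathscr S}\mathscr T$, since $\mathscr S$ is normal. So it suffices to treat the fibres of $\overline{\mathfrak X}\to\mathscr T_k$.

The geometric fibres of this map lie in classes, so $\mathcal P$ is constant on them. We claim that $\mathcal P$ descends to $\mathscr T_k$. Consider it in any representation. Modulo $p$ it descends by 2.1 (e). Given a basis modulo $p^n$, locally on the base, its liftings modulo $p^{n+1}$ define an extension of $O$ by a free module. This extension splits on the fibres, so it descends by 2.1 (e). The Frobenius and the tensor structure descend by full faithfulness. This proves the claim.

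On the fibre over a geometric point of $\mathscr T_k^\diamond$, the shtuka is therefore constant. So $u$ maps that fibre to a geometric fibre of $\mathrm{Igs}\to\mathrm{Bun}_G$. The source is proper and connected, and functions separate the points of the target. Hence the map is constant.

**Step 2: each class maps to one point of $\mathscr S$.** By constructibility it suffices to treat the class of a closed point $z$. Write $u(z)=(i,m)$, with $i\in\mathrm{Ig}^b(\operatorname{Spd}k)$ and $m\in M_b^{\rm int}(k)$. The point $i$ defines $\theta:M_b^{\rm int}\to\mathscr F$.

Let $\hat M$ be the completion of $M_b^{\rm int}$ at $m$. Its generic fibre $\hat M_\eta$ is connected [PR, Prop. 3.4.1]. By 5.3.1, a classical point of $\mathfrak X'_\eta$ specializing into the class of $z$ maps into $\theta(\hat M_\eta)$. The converse holds because $\mathscr F$ is separated.

The class has finite image in $\mathscr S$, as $\mathcal L$ is trivial on it. So the classical points of $\hat M_\eta$ specialize to finitely many points of $\mathscr S$. By connectedness they specialize to a single one.

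**Step 3: $v$ is constant on the fibres of $u$.** Let $c$, $c'$ be $\operatorname{Spa}C$-valued points of characteristic $p$ with $u(c)=u(c')$. They come from points $z,z'\in\overline{\mathfrak X}(V)$, where $V=O_C$.

The isomorphism of their shtukas extends to $W(V)$ [SW, Thms. 13.2.1 and 14.2.1]. Give $V$ the discrete topology. The locus in $\operatorname{Spd}V$ where this isomorphism lifts to $\mathrm{Igs}$ is closed, and it contains $\operatorname{Spa}C$.

Letting the absolute value of a pseudo-uniformizer of $C$ tend to $1$, we see that this locus contains the generic point with its trivial valuation. So the generic points of $z$ and $z'$ are equivalent. By Step 2, $v(c)=v(c')$.

Hence $\mathscr S^\diamond\simeq\mathscr F$. ∎

**6.6. Proof of 1.6 2).** Since the norm is Galois invariant, $A$ descends to $O_E$.

Keep the notation of Step 2 above, and let $s$ be the image of $z$ in $\mathscr S$. The map $\theta$ sends $\hat M$ to the completion $\hat{\mathscr S}_s^\diamond$. We show that it is an isomorphism onto it.

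A point of $\hat{\mathscr S}_s^\diamond$ lifts v-locally to a point of $\mathfrak X'^\diamond$ which is congruent to a point of the fibre over $s$. That fibre is the class of $z$. So by 5.3.1 the point lifts to $\hat M$.

Two geometric points of $\hat M$ with the same image differ by an automorphism $j$ of $i$. The group $\operatorname{Aut}(\mathcal E_b)$ is an extension of $J_b(\mathbb Q_p)$ by a nilpotent group built from $\mathbb Q_p$-Banach spaces. The image of $j$ in $J_b(\mathbb Q_p)$ lies in the compact stabilizer of $m$. So $j$ generates a relatively compact subgroup, and $j=1$ by 5.1. Thus $\hat M\simeq\hat{\mathscr S}_s^\diamond$, compatibly with the shtukas.

Prime-to-$p$ Hecke operators preserve the norms, so they extend to finite maps of the schemes $\mathscr S$. They commute with $\Theta$, so they identify the completions. They are therefore étale, by [SW, Prop. 18.4.1].

The remaining condition of [PR], the extension of points over discrete valuation rings, follows from properness. If $\mathcal G$ is reductive, then $\hat M\simeq\operatorname{Spd}O_{\breve E}[[t_1,\dots,t_d]]$ by [It], and so $\mathscr S$ is smooth. ∎

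**6.7. Complements.** **1)** For two parahoric models $\mathcal G$ and $\mathcal G'$, part 1) of 1.6 gives a canonical isomorphism
$$\mathscr S^\diamond\times_{\mathrm{Bun}_G}\mathrm{Sht}_{\mathcal G'}\simeq\mathrm{Sht}_{\mathcal G}\times_{\mathrm{Bun}_G}\mathscr S'^\diamond.$$
This provides $p$-power isogenies and Serre–Tate lifting in perfectoid families, although no abelian scheme is available.

**2)** The hypothesis on compact factors was used only to make the Shimura varieties of $G$ and $G'$ projective. So 1.5 and 1.6 also hold, under the same condition on the centre, whenever $G^{\rm ad}$ is anisotropic and $G_{\mathbb Q_p}$ is quasi-split.

**3)** The full conjecture also covers non-compact Shimura varieties, and it asks for descent of $\mathrm{Igs}$ to a finite field. We prove neither. Properness enters essentially in 2.4, 3.1, 5.2 and 6.4.
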